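\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\am}{\mathsf{a}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{[\![ #1]\!]}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

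\title[Lattice structure of surface superconductivity]{Exact Lattice Structure of Surface Superconductivity in an Inclined Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Ginzburg--Landau functional on a half-space which describes the superconducting layer of a three-dimensional sample between the second and third critical fields. We prove that its ground state energy is attained exactly by a vortex lattice with one flux quantum per cell. This holds for every field strength in the surface regime when the field is sufficiently close to perpendicular to the boundary, and near the nucleation threshold when it is sufficiently close to parallel. All periodic ground states are such lattices, and minimizers in a box of side $\ell$ are locally close to them outside a set of area $O(\ell)$. We also find the limiting shape of the lattice and the asymptotics of the energy. The proof uses the recent sharp Gaussian minorants for the triangular lattice.
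\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Ginzburg--Landau model}
Ginzburg--Landau theory describes a superconductor by a complex order parameter, whose zeros are the vortices. In a type-II material below the second critical field $H_{C_2}$, the vortices are expected to form Abrikosov's triangular lattice. Between $H_{C_2}$ and the third critical field $H_{C_3}$ only a layer along the boundary remains superconducting; see \cite{FH}.

When the field is tangent to the boundary, this layer has a one-dimensional profile and no vortices, as Correggi and Rougerie proved \cite{CR}. On a three-dimensional sample the field generally crosses the boundary, so that flux has to pass through the layer. Kulik \cite{Ku} predicted in 1968 that it does so through a lattice of surface vortices.

\subsection{Objective of the paper}
Following work of Pan \cite{P}, Fournais, Kachmar and Persson \cite{FKP} reduced the energy of the layer to a quantity $e(b,\nu)$ defined on a half-space. Here $\nu$ is the angle between the field and the boundary, and $1/b$ is the field strength in units of $H_{C_2}$. Fournais, Miqueu and Pan \cite{FMP} computed $e(b,0)$ and proved that $e$ is monotone in $\nu$. For $\nu>0$ they expected a lattice structure, and they constructed periodic solutions, which bound $e(b,\nu)$ from above. To our knowledge, no such bound was known to be sharp for any $\nu>0$ with $e(b,\nu)\ne0$. We prove that lattices are the exact ground states in two regions of parameters.

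There has been recent progress on the planar problem of minimizing the $L^4$ norm in the lowest Landau level. Using the Gaussian minorants constructed by OpenAI \cite{OAI}, Di Fratta and Slastikov \cite{DS1} and Cheng \cite{Ch} showed that the triangular lattice is optimal there. Cheng classified the periodic minimizers, and \cite{DS2} proves asymptotic crystallization for rotating condensates.

The surface problem approaches the planar one only in a limit. At fixed parameters it involves all Landau levels and is not rotation invariant, so the best lattice need not be exactly triangular. Moreover, slow deformations of a lattice cost arbitrarily little energy per unit area. A small perturbation could therefore favour modulated states or a low density of defects. Excluding this is our main task.

\begin{rem}[The constants]
Let $\mu_1(\tau)$ be the lowest Neumann eigenvalue of $-\partial_t^2+(t-\tau)^2$ on $\R_+$. It has a unique, non-degenerate minimum $\Theta_0=\mu_1(\tau_0)$, with positive normalized eigenfunction $u_0$ \cite{FH}. We set $a_1=(\mu_1''(\tau_0)/2)^{1/2}$. For a lattice $\Lambda\subset\R^2$ of covolume $2\pi$ we set $\beta_\Lambda=\sum_{k\in\Lambda}e^{-|k|^2/2}$. For a triangular lattice this is the Abrikosov constant $\beta=1.1595\ldots$, and the shortest vectors have length $r=(4\pi/\sqrt3)^{1/2}$.
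\end{rem}

\subsection{The $3$D surface energy}
On $\R^3_+=\{x_1>0\}$ let $\mathbf A_\nu=(0,0,x_2\sin\nu-x_1\cos\nu)$, and for $0<b\le1$ consider
\begin{equation}\label{GL}
\mathscr E(\varphi;D)=\int_{\R_+\times D}\Big(|(-i\nabla+\mathbf A_\nu)\varphi|^2-b|\varphi|^2+\frac b2|\varphi|^4\Big)\,dx .
\end{equation}
We always assume that $\varphi$ and $(-i\nabla+\mathbf A_\nu)\varphi$ are in $L^2(\R_+\times D)$ for bounded $D\subset\R^2$.

Let $E(b,\nu,\ell)$ be the minimum of \eqref{GL} for $D=(-\ell,\ell)^2$, with Dirichlet conditions on the lateral faces. By \cite{FKP} the minimum is attained, and the limit
\[
e(b,\nu)=\lim_{\ell\to\infty}\frac{E(b,\nu,\ell)}{4\ell^2}
\]
exists. Let $\zeta=\zeta(\nu)$ be the bottom of the Neumann spectrum of $(-i\nabla+\mathbf A_\nu)^2$ on $\R^3_+$. Then $\zeta<1$ for $\nu<\frac\pi2$, and $e(b,\nu)=0$ for $b\le\zeta$. The surface regime is thus $\zeta(\nu)<b\le1$.

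\begin{defn}
A state $\varphi$ is \emph{periodic} with respect to a lattice in the boundary plane if, for each lattice vector $(p_2,p_3)$, the function
$e^{-ip_2x_3\sin\nu}\varphi(x_1,x_2-p_2,x_3-p_3)$ is a constant unimodular multiple of $\varphi$. Its \emph{energy per unit area} is $\mathscr E(\varphi;D)/|D|$, where $D$ is a cell. If $\varphi\neq0$, then $|D|\sin\nu/2\pi$ is an integer, the number of flux quanta per cell.
\end{defn}

\subsection{Statement of the results}
We consider the two regimes
\begin{align*}
\text{(I)}\quad&\nu_1<\nu<\tfrac\pi2,\qquad \zeta(\nu)<b\le1,\\
\text{(II)}\quad&0<\nu<\nu_0,\qquad \zeta(\nu)<b<\zeta(\nu)+e^{-1/\nu}.
\end{align*}

\begin{thm}\label{thm:main}
There exist $0<\nu_0<\nu_1<\frac\pi2$ with the following property. For $(b,\nu)$ in regime {\rm(I)} or {\rm(II)} there is a non-empty family $\mathcal G$ of periodic critical points of \eqref{GL}, each with one flux quantum per cell, such that:
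\begin{enumerate}[label=\rm(\roman*)]
\item The energy per unit area of every $\Psi\in\mathcal G$ equals $e(b,\nu)$. On the boundary plane $\Psi$ has exactly one zero per cell, and this zero is non-degenerate.
\item Every other periodic state, with any lattice and any number of flux quanta, has strictly larger energy per unit area.
\item $E(b,\nu,\ell)=4\ell^2e(b,\nu)+O(\ell)$. If $\varphi_\ell$ is a minimizer and $\eta,R>0$ are fixed, the set of $x'\in(-\ell,\ell)^2$ with
\[
\inf_{\Psi\in\mathcal G}\|\varphi_\ell-\Psi\|_{L^2((0,R)\times B(x',R))}>\eta
\]
has area $O(\ell)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:asy}
As $\nu\to\frac\pi2$ we have $1-\zeta\sim\frac18\cos^4\nu$. Uniformly for $b\in(\zeta,1]$,
\[
e(b,\nu)\sim-\frac{2}{3\beta}\big(\sqrt{1-\zeta}-\sqrt{1-b}\big)^2\big(\sqrt{1-\zeta}+2\sqrt{1-b}\big),
\]
and the lattices of the states in $\mathcal G$ approach the set of triangular lattices. As $\nu\to0$ in regime {\rm(II)},
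\[
e(b,\nu)\sim-\frac{(b-\zeta)^2}{2\beta\,\Theta_0\|u_0\|_{L^4}^4},
\]
and the images of the lattices under $(x_2,x_3)\mapsto\sqrt{\sin\nu}\,(a_1^{1/2}x_2,a_1^{-1/2}x_3)$ approach the set of triangular lattices.
\end{thm}

The remaining parameters are not covered, and we do not determine the optimal orientations of the lattice. The only recent result used in the proofs is Theorem~\ref{thm:cert} below, which is computer-assisted and is quoted from the preprints \cite{OAI,Ch}.

Section~\ref{sec:lin} treats the linear problem. In Section~\ref{sec:plane} we write the planar energy as the mean of a square, and we classify the states for which this square vanishes. Section~\ref{sec:gen} shows that exact crystallization survives a general class of perturbations. There we fit a lattice near each point and expand around it, a scheme familiar from Theil's work on particle systems \cite{Th}. The key point is that the first order terms form a divergence, up to errors that can be absorbed. Section~\ref{sec:surf} applies this to the half-space.

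\section{The linear problem}\label{sec:lin}

\subsection{Landau levels}
From now on $y,z$ denote points of $\R^2$, and $y\wedge z=y_1z_2-y_2z_1$. Scalar products $(\cdot,\cdot)$ are antilinear in the first entry. The magnetic translations
\[
R_a\psi(y)=e^{\frac i2a\wedge y}\psi(y-a),\qquad R_aR_{a'}=e^{\frac i2a\wedge a'}R_{a+a'},
\]
commute with $\mathsf s=i\partial_2+y_1/2$ and $\mathsf p=-i\partial_1+y_2/2$. A function is called periodic if it is an eigenfunction of $R_a$, with unimodular eigenvalue, for all $a$ in some lattice. We write $\av{\cdot}$ for the mean over a cell.

Put $A=\mathsf s+i\mathsf p$ and $g=e^{-|y|^2/4}$. The lowest Landau level $\cF$ consists of the polynomially bounded solutions of $Au=0$. These are the functions $u=F(y_1+iy_2)g$ with $F$ entire. Hence $|u(y)|\le C\|u\|_{L^2(B(y,1))}$, and locally bounded sequences in $\cF$ have locally uniformly convergent subsequences. The projection onto $\cF$ is $P\psi=\frac1{2\pi}\int\psi(a)R_ag\,da$.

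Let $h_n(s)$ be the normalized Hermite functions. On $L^2(\R)$ we also write $A=s+\partial_s$, and we set $\|\xi\|_M=\|(1+A^*A)^{M/2}\xi\|$. For $\xi=\sum\xi_nh_n$ and $u\in\cF$ define
\[
\xi\odot u=\sum_n\xi_n(2^nn!)^{-1/2}(A^*)^nu=\frac1{2\pi}\int u(a)R_a(\xi\odot g)\,da .
\]
Each Schwartz seminorm of $\xi\odot g$ is bounded by some $\|\xi\|_M$.

A periodic $\psi$ decomposes as $\sum h_n\odot\psi_n$ with $\psi_n\in\cF$. We put $\boldsymbol\psi(y)=\sum\psi_n(y)h_n$. The map $\psi\mapsto\boldsymbol\psi$ is an isometry in mean square, and it turns $\mathsf s,\mathsf p$ into $s,-i\partial_s$. Its adjoint on periodic $L^2(\R)$-valued fields is the contraction
\begin{equation}\label{J}
J\mathbf f=\frac1{2\pi}\int R_a(\mathbf f(a)\odot g)\,da,\qquad J\boldsymbol\psi=\psi .
\end{equation}

\begin{nota}
These operations will be applied at fixed depth $t>0$. A function $\xi(t,s)$ is called a \emph{profile}. We write $\xi=\xi_0(t)h_0+\xi_\perp$ and $\psi=\psi_0+\psi_\perp$, with $\psi_0=P\psi$. We set $\varpi(t)=(1+t)^{-1}$, and $\cB_M$ is the space of profiles with norm $\sup_t\|\xi(t)\|_M/\varpi(t)$.
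\end{nota}

We use a different change of variables in each regime, followed by the gauge transformation $e^{iy_1y_2/2}$. In regime (I) we take
\[
\eps=\cot\nu,\quad \gamma=\frac{\eps^2}{\sqrt8},\quad t=\frac{\gamma x_1}{\sin\nu},\quad y=(x_2\sin\nu-x_1\cos\nu,\,-x_3).
\]
In regime (II) we take
\[
\hbar=\Big(\frac{\sin\nu}{a_1}\Big)^{1/2},\quad t=x_1,\quad y=\Big(\frac{x_2\sin\nu-\tau_0}{\hbar},\,-\hbar x_3\Big).
\]
The two notions of periodicity correspond, and one flux quantum has $y$-area $2\pi$. The magnetic Laplacian acts on $\boldsymbol\psi(y)$, for each $y$, as the operator $L$ with quadratic form
\begin{align*}
\text{(I)}\quad&\|\gamma\partial_t\xi\|^2+\|(\partial_s-\eps\gamma\partial_t)\xi\|^2+\|s\xi\|^2,\\
\text{(II)}\quad&\|\partial_t\xi\|^2+\|a_1\hbar\,\partial_s\xi\|^2+\|(t\cos\nu-\tau_0-\hbar s)\xi\|^2 .
\end{align*}
This is the half-plane operator of \cite[Section 2]{FMP} in other coordinates. Its lowest eigenvalue $\zeta$ is simple and isolated. Let $\phi$ be the positive normalized eigenfunction, $\Gamma$ the distance from $\zeta$ to the rest of the spectrum, and $\mathcal R$ the inverse of $L-\zeta$ on $\phi^\perp$, extended by $\mathcal R\phi=0$.

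\subsection{Nearly perpendicular field}
\begin{prop}\label{prop:perp}
As $\nu\to\frac\pi2$ we have $\Gamma\ge1-\zeta\sim\gamma^2$ and
\begin{equation}\label{high}
\|\xi_\perp\|^2\le C(\xi,(L-\zeta)\xi)+C\gamma^2\|\xi\|^2 .
\end{equation}
For each $M$, we have $\phi\to\sqrt2e^{-t}h_0$ in $\cB_M$, and $\mathcal R$ has norm $O(\gamma^{-2})$ on $\cB_M$.
\end{prop}

\begin{proof}
Write $\xi=\alpha h_0+\eta$ with $\eta=\xi_\perp$, and let primes denote $t$-derivatives. Set
\[
\fn(\eta)=\|\eta'\|^2+\gamma^{-2}\|A\eta\|^2,\qquad \upsilon=\tfrac\eps2e^{-\sqrt2t/\gamma}h_1,\qquad \iota\alpha=\alpha h_0+\alpha(0)\upsilon .
\]
Then $\fn(\upsilon,\eta)=\eps\eta_1(0)/(\sqrt2\gamma)$ and $\fn(\upsilon)=1$. Since $\partial_sh_0=-h_1/\sqrt2$, one integration by parts shows that the form $\fq$ of $\gamma^{-2}(L-1)$ equals $\fq^0+\fq^1$, where
\begin{equation}\label{split}
\begin{aligned}
\fq^0(\xi)&=\|\alpha'\|^2-|\alpha(0)|^2+\fn(\xi-\iota\alpha),\\
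\fq^1(\xi)&=\eps^2\|\xi'\|^2-2\eps\gamma^{-1}\Re\big[(\partial_s\eta,\eta')+\sqrt2(\alpha',\eta_1)\big].
\end{aligned}
\end{equation}
As $\|\eta\|+\|\partial_s\eta\|\le C\|A\eta\|$, we have $|\fq^1(\xi)|\le C\eps(\|\alpha'\|^2+\fn(\eta))$. The Robin form $\|\alpha'\|^2-|\alpha(0)|^2$ has the single negative eigenvalue $-1$, with eigenfunction $e^{-t}$. So the bottom of $\fq$ is $-1+O(\eps)$. Also $\fq\ge0$ on the hyperplane $\alpha(0)=0$, and $\fq(\xi)+C\|\xi\|^2\ge c\,\fn(\eta)$. This proves the first sentence.

Fix $M$ and put
\[
[\xi]_j=\sup_{\tau\ge0}(1+\tau)^j\Big(\int_\tau^{\tau+1}\|\xi\|_M^2\,dt\Big)^{1/2}.
\]
Let $\cX_{i,j}$ be the space with norm $[\xi]_i+[\xi']_j+\gamma^{-1}[A\xi]_j$. Let $\cY_{i,j}$ be the space of functionals
$\xi\mapsto(\xi,F_0)+(\xi',F_1)+\gamma^{-1}(A\xi,F_2)$, with norm $\inf([F_0]_i+[F_1]_j+[F_2]_j)$. For indices at least $1$ we have three facts.
\begin{enumerate}[label=(\alph*)]
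\item $\fq^1$ maps $\cX_{i,j}$ to $\cY_{i',j}$ with norm $O(\eps)$.
\item If $F=F_\perp$, then $(\cdot,F)$ has norm at most $C\gamma[F]_j$ in $\cY_{i,j}$.
\item On profiles orthogonal to $h_0$, the form $\fn$ has a uniformly bounded inverse $\cY_{j,j}\to\cX_{j,j}$.
\end{enumerate}
The first two are immediate. For (c), test the equation with $e^{-2|t-\tau|}(1+A^*A)^M\eta$; the derivative of the weight is absorbed because $\gamma$ is small.

For complex $\lambda$ with $|\lambda-1|=\frac12$, the Robin resolvent $(-\partial_t^2+\lambda)^{-1}$ has an exponentially decaying kernel. By (a)--(c) and a Neumann series,
\[
(\fq+\lambda)^{-1}=\iota(-\partial_t^2+\lambda)^{-1}\iota^*+\fn^{-1}+O(\eps)\qquad\text{from }\cY_{1,1}\text{ to }\cX_{1,1}.
\]
The projection onto $\phi$ and the operator $\gamma^2\mathcal R$ are Cauchy integrals of this resolvent over the circle. Since $\cX_{1,1}\subset\cB_M\subset\cY_{1,1}$ and $\upsilon=O(\eps)$ in $\cB_M$, the second sentence follows.
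\end{proof}

\subsection{Nearly parallel field}
\begin{prop}\label{prop:par}
As $\nu\to0$ we have $\Gamma\ge c\nu$. For each $M$, we have $\phi\to u_0h_0$ in $\cB_M$, and $\mathcal R$ has norm $O(\nu^{-C_M})$ on $\cB_M$.
\end{prop}

\begin{proof}
By \cite{BDPR}, the $n$-th eigenvalue of $L$ is $\Theta_0+(2n-1)a_1\nu+o(\nu)$. This gives the bound on $\Gamma$.

We use the usual quasimodes, obtained by solving $L\phi=\zeta\phi$ in powers of $\hbar$ with leading term $u_0(t)h(s)$. The equation of order $\hbar$ is solvable because $\mu_1'(\tau_0)=0$. At order $\hbar^2$, solvability requires $h$ to be an eigenfunction of $a_1^2(s^2-\partial_s^2)$, and we take $h=h_0$. Each later step inverts $-\partial_t^2+(t-\tau_0)^2-\Theta_0$ on $u_0^\perp$ and $A^*A$ on $h_0^\perp$, so all coefficients are Schwartz functions. By the gap, the normalized truncations approximate $\phi$ in $L^2$ to any order in $\nu$. In particular
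\begin{equation}\label{gap}
\|\xi\|^2\le C\nu^{-1}(\xi,(L-\zeta)\xi)+C|(u_0h_0,\xi)|^2 .
\end{equation}

Apply \eqref{gap} to $e^{-\nu|t-\tau|}D\xi$, where $D=s^j\partial_s^k$ and $j+k\le M$, after the usual regularization. The weight produces an error of relative size $\nu$. The commutator $[D,L]$ is a sum of lower order monomials multiplied on the left by $1$, $\partial_s$ or $t\cos\nu-\tau_0-\hbar s$. These three operators are controlled by the form norm, up to powers of $\nu$. By induction on $j+k$ and the Sobolev inequality in $t$,
\[
\|\xi\|_{\cB_M}\le C\nu^{-C_M}\big(\|(L-\zeta)\xi\|_{\cB_M}+\|\xi\|\big).
\]
This bounds $\mathcal R$. Applied to the difference between $\phi$ and a quasimode of high order, it gives the convergence of $\phi$.
\end{proof}

\section{The planar problem}\label{sec:plane}

Let $\mathcal T$ be the set of $\vt\in\cF$ with $\av{|\vt|^2}=1$ that are periodic with respect to a lattice $\Lambda=\Lambda(\vt)$ of covolume $2\pi$. We recall some classical facts \cite{ABN,Fo}. Such a $\vt$ is a theta function. It is determined by $\Lambda$ up to a phase and a magnetic translation, and it has one simple zero per cell.

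Let $\cP_j$ denote the real polynomials of degree at most $j$. The operators $iPXP$, $X\in\cP_2$, generate the group of phases, magnetic translations and metaplectic operators. This group acts transitively on $\mathcal T$ with discrete stabilizers. We therefore identify the tangent space at $\vt$ with $\cP_2$, through $X\mapsto iP(X\vt)$. The quadratic part of $X$ deforms the lattice by its Hamiltonian flow, and $R_a$ acts on tangent vectors by $X\mapsto X(\cdot-a)$.

\begin{nota}
The states with a triangular lattice form a compact manifold $\cM_0\subset\mathcal T$ of dimension $4$, with tangent space $\cP_1\oplus\R|y|^2$.
\end{nota}

\subsection{The quartic energy as a square}
We use the Fourier transform $\widehat F(k)=\frac1{2\pi}\int e^{-ik\wedge y}F(y)\,dy$. The support of $\widehat F$ is called the spectrum of $F$.

\begin{thm}[\cite{OAI,Ch}]\label{thm:cert}
Let $\Lambda$ be triangular, of covolume $2\pi$.
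\begin{enumerate}[label=\rm(\alph*)]
\item For each $\alpha>0$ there is a real radial Schwartz function $F_\alpha$ with $F_\alpha\le e^{-\alpha|k|^2}$ and $\widehat F_\alpha\ge0$, with equality in both inequalities on $\Lambda\setminus\{0\}$.
\item One can choose $F_{1/2}$ so that $\widehat F_{1/2}(k)\ge c\dist(|k|^2/r^2,\{1,3,4\})^2$ for $|k|\le2r$, with $c>0$.
\end{enumerate}
\end{thm}

Part (a) is \cite[Theorem 1.2]{OAI}, rescaled. Part (b) is contained in \cite[Proposition 4.3]{Ch}, where it is deduced from the sign estimates in \cite[Sections 4--6]{OAI}.

Put $V_\alpha=e^{-\alpha|k|^2}-F_\alpha+\widehat F_\alpha\ge0$ and $V=V_{1/2}$. By Poisson summation, $V_\alpha(0)$ is the sum of $e^{-\alpha|k|^2}$ over the triangular lattice, and $\beta_\Lambda=\sum_{k\in\Lambda}V(k)$ for every $\Lambda$ of covolume $2\pi$. The triangular lattices form a circle in the space of these lattices. Since a triangle is determined by its side lengths, (b) gives, near this circle,
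\begin{equation}\label{nondeg}
\beta_\Lambda\ge\beta+c\dist(\Lambda,\text{triangular lattices})^2 .
\end{equation}

On $\cF$ we have $Pe^{ik\wedge y}P=e^{-|k|^2/4}R_k$. Hence, for $u,w\in\cF$ and in the sense of distributions,
\begin{equation}\label{amb}
\widehat{\bar uR_pw}(k)=e^{(|k-p|^2-|k|^2)/4}\,e^{\frac i2p\wedge k}\,\widehat{\bar uw}(k-p).
\end{equation}

Let $u\in\cF$ be bounded and put $\rho=|u|^2$. In this section $\av\cdot$ is extended to a translation invariant mean on the bounded uniformly continuous functions. Define an even positive measure $S$ by
\[
\av{\rho\,\rho(\cdot-p)}=\int e^{ik\wedge p}e^{-|k|^2/2}\,dS(k).
\]
By \eqref{amb}, the spectral measure of $\bar uR_pu$ is the image of $e^{-|k-p|^2/2}dS(k)$ under $k\mapsto p-k$. Since $|\bar uR_pu|^2=\rho\,\rho(\cdot-p)$, the last integral also equals $\int e^{-|k-p|^2/2}dS$. So $S$ is translation bounded and $\widehat S=S$. Therefore
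\begin{equation}\label{LP}
\int e^{-\alpha|k|^2}dS=\int V_\alpha\,dS,\qquad\text{and in particular}\quad\av{|u|^4}=\int V\,dS .
\end{equation}
For periodic $u$ this is the argument of \cite{DS1,Ch}, and the underlying formula for $\av{|u|^4}$ goes back to Nier \cite{Ni}.

We now take a square root of $V$. All elements of $\cF$ met below are $O(|y|^{N_0})$ for one fixed $N_0$, and we fix $N$ much larger than $N_0$. By Bony's theorem \cite{Bo}, a non-negative $C^{2N}$ function on an interval is a sum of two squares of $C^N$ functions. Apply this to $\tau^{-2N}V$ as a function of $\tau=(1+|k|^2)^{-1}$, which is smooth on $[0,1]$. We get
\[
V=|m|^2,\qquad m\in C^N(\R^2;\mathbb C)\text{ radial},\qquad \partial^jm=O(|k|^{-2N})\quad(|j|\le N).
\]
In $|k|\le2r$, the function $m$ vanishes only on the circles of radii $r$, $\sqrt3r$ and $2r$. Near the first circle it is $|k|^2-r^2$ times a non-vanishing $C^{N-1}$ function.

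For $u\in\cF\cap L^2$ define
\[
\Phi(u)(y)=\frac1{4\pi^2}\int m(k)e^{ik\wedge y}(u,R_{-k}u)\,dk,\qquad\text{so that}\quad\widehat{\Phi(u)}=m\,e^{|k|^2/4}\,\widehat{|u|^2}.
\]
Insert $u=Pu$. The kernel of $R_{-k}P$ is a Gaussian in $k+z-z'$ times a phase which depends on $k$ through $-\frac12k\wedge(z+z')$. Integration by parts in $k$ thus gives
\begin{equation}\label{kernel}
\Phi(u)(y)=\iint\mathcal K(y;z,z')\,\bar u(z)u(z')\,dz\,dz',\qquad|\mathcal K|\le C(1+|z-y|+|z'-y|)^{-N},
\end{equation}
with similar bounds for the $y$-derivatives. This defines $\Phi$ on all the functions we need, and $\Phi(R_au)=\Phi(u)(\cdot-a)$.

Since $|m(0)|^2=\beta$, \eqref{LP} gives, for periodic $u$ and real $f$,
\begin{equation}\label{SOS}
\tfrac12\av{|u|^4}-\beta f^2\av{|u|^2}+\tfrac\beta2f^4=\tfrac12\av{|\Phi(u)-m(0)f^2|^2}.
\end{equation}
In particular $\Phi(\vt)=m(0)$ for $\vt\in\cM_0$.

\subsection{Two Liouville theorems}
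\begin{lem}\label{lem:linL}
Let $\vt\in\cM_0$ and $w\in\cF$. If $\Phi'(\vt)w=0$, then $w$ is tangent to $\cM_0$ at $\vt$.
\end{lem}

\begin{proof}
Put $c=\widehat{\bar\vt w}$ and $c^*=\widehat{\bar w\vt}$, so that $c^*(k)=\overline{c(-k)}$. The equation reads $m(c+c^*)=0$. For $p\in\Lambda(\vt)$, formula \eqref{amb} shows that $c(k-p)$ and $c^*(k-p)$ equal $e^{\frac i2p\wedge k}c(k)$ and $e^{-\frac i2p\wedge k}c^*(k)$, up to a common non-vanishing smooth factor. Hence, on $|k|<r$,
\[
c^*=-c,\qquad m(k-p)\sin(\tfrac12p\wedge k)\,c=0\qquad(p\in\Lambda(\vt)).
\]

Let $0<|k|\le r/\sqrt3$. Choose a shortest vector $p$ that is not parallel to $k$ and has $p\cdot k\le0$. Then $r<|k-p|<\sqrt3r$ and $0<|p\wedge k|<2\pi$, so $c$ vanishes near $k$. The lattice translates of the disc $|k|\le r/\sqrt3$ cover the plane. Hence $w$ is determined by the germ of $c$ at $0$, which is a distribution supported at $0$.

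This germ is annihilated by $(2p\cdot k-|k|^2)(p\wedge k)$ for each shortest $p$. The quadratic parts of these polynomials span the harmonic quadratics, whose multiples span all cubics. By Nakayama's lemma, the ideal that the polynomials generate in the formal power series contains all terms of degree three and higher. It therefore has complex codimension $6-2=4$. The condition $c^*=-c$ leaves at most four real dimensions, and the tangent space of $\cM_0$ already provides four.
\end{proof}

\begin{prop}\label{prop:L}
If $u\in\cF$ and $\Phi(u)=m(0)$, then $u\in\cM_0$.
\end{prop}

For periodic $u$ this is Cheng's equality case \cite{Ch}. We need it without periodicity, in order to exclude isolated defects and grain boundaries of zero energy.

\begin{proof}
Let $\mathcal N$ be the set of solutions. Fix an even Schwartz function $\kappa>0$ with integral $1$ and spectrum in $|k|<r/4$. For $u\in\mathcal N$ we have $m\,\widehat{(\rho-1)}=0$, so $\kappa*\rho=1$. Thus $\mathcal N$ is uniformly bounded, and it is compact for locally uniform convergence. Put $a_p=\kappa*(\bar uR_pu)$. For $|\varsigma|=1$,
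\begin{equation}\label{pos}
\Pi:=\kappa*|R_pu-\varsigma u|^2=2-2\Re(\bar\varsigma a_p)\ge0 .
\end{equation}
So $|a_p|\le1$, and equality at one point makes $u$ an eigenfunction of $R_p$.

\smallskip\noindent\emph{Step 1.} We claim that there are $M_0$ and a ball $B$ such that, for $u\in\mathcal N$ and $|p|=r$,
\begin{equation}\label{prop}
\int(1+|y|)^{-M_0}|R_pu-\varsigma u|^2\le C\int_B|R_pu-\varsigma u|^2 .
\end{equation}
By \eqref{amb} and the simple zero of $m$, we have $(|k|^2-2p\cdot k)\widehat a_p=0$. After a rotation, the real operator $\mathcal D=\Delta^2+4r^2\partial_1^2$ therefore annihilates $a_p$, and hence also $\Pi$.

Let $\varrho=y_1^2+y_2^4$ and $\sigma=y_2^4/\varrho\in[0,1]$. Direct differentiation gives
\begin{align*}
\partial_1^2\varrho^{-n}&=n\varrho^{-n-1}\big[4(n+1)(1-\sigma)-2\big],\\
\partial_2^4\varrho^{-n}&\ge n\varrho^{-n-1}\big[192(n+2)^3\sigma^3-1152(n+2)^2\sigma^2-24\big].
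\end{align*}
Both brackets are bounded below independently of $n$. For large $n$, the first is large when $\sigma\le\frac12$ and the second is large when $\sigma\ge\frac12$. The other terms of $\mathcal D\varrho^{-n}$ are $O(\varrho^{-n-3/2})$. So for one large $n$ we have $\mathcal D\varrho^{-n}\ge\varrho^{-n-1}$ outside a ball $B'$.

Smooth $\varrho^{-n}$ inside $B'$ and integrate it against $\mathcal D\Pi=0$. Since $\Pi\ge0$, we get $\int(1+|y|)^{-M_0}\Pi\le C\int_{B'}\Pi$ with $M_0=4n+4$. This is \eqref{prop} with the weight $\kappa*1_{B'}$ on the right. That weight decays rapidly, so its tail is absorbed on the left.

\smallskip\noindent\emph{Step 2.} We show that $\cM_0$ is open in $\mathcal N$. Otherwise there are $u_n\in\mathcal N\setminus\cM_0$ converging to some $\vt\in\cM_0$. Let $B''$ be a fixed ball much larger than $B$, and let $\vt_n\in\cM_0$ be nearest to $u_n$ in $L^2(B'')$. Put $w_n=(u_n-\vt_n)/\|u_n-\vt_n\|_{L^2(B'')}$.

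If $R_p\vt_n=\varsigma\vt_n$ and $|p|=r$, then \eqref{prop} bounds $(R_p-\varsigma)w_n$ in the weighted norm. Summing along lattice paths gives $|w_n|\le C(1+|y|)^{M_0}$. A subsequence therefore converges to some $w\ne0$ with $\Phi'(\vt)w=0$. This $w$ is orthogonal in $L^2(B'')$ to the tangent space of $\cM_0$, which contradicts Lemma~\ref{lem:linL}.

\smallskip\noindent\emph{Step 3.} Let $u\in\mathcal N$ and $\mu=S(\{|k|=r\})$. In $|k|<\sqrt3r$, the measure $S$ consists of a unit mass at $0$ and the mass $\mu$ on this circle. By \eqref{LP}, $\int e^{-\alpha|k|^2}dS\ge V_\alpha(0)\ge1+6e^{-\alpha r^2}$. Letting $\alpha\to\infty$ gives
\begin{equation}\label{six}
\mu\ge6 .
\end{equation}
We deduce that $\sup_{|p|=r}\|a_p\|_\infty=1$. Suppose that this supremum is $1-\eta$ with $\eta>0$.

Divide the circle into $6n$ equal open arcs whose endpoints carry no mass, and let $p_j$ be their midpoints. Choose smooth $0\le\chi_j\le1$, supported in the sector of the $j$-th arc and within $C/n$ of $p_j$, with $\sum\int\chi_j\,dS\ge\mu-1/n$. Define
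\[
\widehat c_j(k)=\chi_j(p_j-k)\,\widehat{\bar uR_{p_j}u}(k),\qquad w=\sum_j\bar c_j\,R_{p_j}u .
\]
From the spectral measure of $\bar uR_pu$ we obtain $\av{\bar uw}\ge\mu-C/n$ and $\sum\av{|c_j|^2}\le\mu$.

Next, $|w|^2=\sum c_i\bar c_j\,\overline{R_{p_i}u}\,R_{p_j}u$. The spectrum of the $(i,j)$ term consists of points $k'-k+k''$, where $k$ is in the $i$-th arc, $k'$ is in the $j$-th arc, and $k''$ is in the spectrum of $\rho$. Its mean vanishes unless $|k-k'|\in\{0,r,\sqrt3r,2r\}$ can occur. In that case the angle between $k$ and $k'$ is a multiple of $\pi/3$, so $i\equiv j\pmod n$.

The spectrum of $c_i\bar c_j$ lies within $C/n$ of the origin. Hence $c_i\bar c_j-\kappa*(c_i\bar c_j)$ is the convolution of $c_i\bar c_j$ with a kernel of $L^1$ norm $O(1/n)$. The mean of the $(i,j)$ term is thus at most
\[
\av{|c_i||c_j|}\,\big(\|a_{p_j-p_i}\|_\infty+C/n\big)
\]
in modulus. For each $i$ six indices $j$ contribute, and two of them have $|p_j-p_i|=r$. So $\av{|w|^2}\le(6-2\eta+C/n)\mu$. By the Cauchy--Schwarz inequality and $\av\rho=1$, we get $\mu\le6-2\eta$ in the limit $n\to\infty$. This contradicts \eqref{six}.

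\smallskip\noindent\emph{Step 4.} By Step 3, \eqref{pos} and compactness, some limit $\tilde u\in\mathcal N$ of translates of $u$ is an eigenfunction of an $R_p$ with $|p|=r$. The spectrum of $|\tilde u|^2$ then lies on the lines $k\wedge p\in2\pi\Z$. These meet the circle $|k|=r$ in the six vertices $p_j$ of a regular hexagon.

For $\tilde u$, each $a_{p_j}$ is bounded and has spectrum in $\{0\}$. So it is constant, and $S(\{p_j\})=|a_{p_j}|^2\le1$. By \eqref{six} all six masses equal $1$, and hence $\tilde u\in\cM_0$. By Step 2 some translate of $u$ lies in $\cM_0$, and then so does $u$.
\end{proof}

\section{Ground state energy of a generalized problem}\label{sec:gen}

\subsection{Generalization of the initial problem}
Let $q$ be a closed semibounded quadratic form on profiles. For periodic $\psi(t,y)$ define
\begin{equation}\label{Egen}
\mathcal E(\psi)=\Big\langle q(\boldsymbol\psi(y))+\frac12\int_0^\infty|\psi(t,y)|^4\,dt\Big\rangle .
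\end{equation}

Let $\vt\in\mathcal T$ have lattice $\Lambda$. The functions with the same periodicity as $\vt$ are the functions $\xi\odot\vt$. There are Weyl operators $U_k$ on $L^2(\R)$ with $e^{ik\wedge y}(\xi\odot u)=U_k\xi\odot R_ku$. Expanding $|\xi\odot\vt|^2$ in a Fourier series, we find
\[
|\xi\odot\vt|^2\,\xi\odot\vt=N_\Lambda(\xi)\odot\vt,\qquad N_\Lambda(\xi)=\sum_{k\in\Lambda}(U_k\xi,\xi)\,U_k\xi .
\]
Note that $(h_0,N_\Lambda(h_0))=\beta_\Lambda$. For $M\ge2$ the cubic map $N_\Lambda$ is bounded for $\|\cdot\|_M$, because this norm is equivalent to the $H^M$ norm of $\xi\odot\vt$ on a cell. By the formula, each $\Lambda$-derivative of $N_\Lambda$ is bounded with a finite loss in $M$. The function $\xi\odot\vt$ is a critical point of $\mathcal E$ exactly when
\begin{equation}\label{EL}
q\,\xi+N_\Lambda(\xi)=0
\end{equation}
in the weak sense.

We consider a \emph{sequence} of such forms, and we suppress its index. The symbol $o(1)$ refers to this sequence, and the constants $c,C$ do not depend on it. We make two assumptions.

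\begin{enumerate}[label=(H\arabic*)]
\item There are functions $f(t)$ with $0\le f\le C\varpi$ and $f\ge c$ on $[0,1]$, profiles $\chi=\chi_\perp$ tending to $0$ in every $\cB_M$, and numbers $K\to\infty$, such that
\[
q_+(\xi):=q(\xi)+\beta\int f^2|\xi_0|^2dt\ \ge\ c\,\mathcal Z(\xi)-o(1)|\am(\xi)|^2 .
\]
Here $\am(\xi)=\int_0^1\xi_0/f\,dt$ and
\[
\mathcal Z(\xi)=\int\varpi^2|\xi_0-\am(\xi)f|^2dt+K\|\xi_\perp-\am(\xi)\chi\|^2 .
\]
\item For $\Lambda$ in a fixed neighbourhood of the circle of triangular lattices, \eqref{EL} has solutions $\xi_\Lambda$ with the following property. For all $j$ and $M$, the difference $\xi_\Lambda-f_\Lambda h_0$ tends to $0$ as a $C^j$ function of $\Lambda$ with values in $\cB_M$. Here $f_\Lambda=(\beta/\beta_\Lambda)^{1/2}f$.
\end{enumerate}

Write $v(\vt)=\xi_{\Lambda(\vt)}\odot\vt$ and $W(\Lambda)=\mathcal E(v(\vt))+\frac\beta2\int f^4$. By \eqref{EL} and (H2),
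\begin{equation}\label{W}
W(\Lambda)=\frac\beta2\Big(1-\frac\beta{\beta_\Lambda}\Big)\int f^4+o(1)\qquad\text{in every }C^j .
\end{equation}
By \eqref{nondeg}, the minima of $W$ on small discs transversal to the circle form a closed curve, which converges to the circle in every $C^j$. Let $W_*$ be the minimum of $W$ on this curve.

Along the curve, $W-W_*$ is non-negative and its second derivative is $o(1)$. The transversal derivatives of $W$ vanish there. Hence
\begin{equation}\label{torque}
|dW|^2\le o(1)(W-W_*)\qquad\text{on the curve.}
\end{equation}
Let $\cM$ be the set of $\vt\in\mathcal T$ whose lattice lies on the curve. It is a compact manifold converging to $\cM_0$. Its tangent spaces are $\cP_1\oplus\R X_\Lambda$, where $X_\Lambda$ is a quadratic form close to $|y|^2$.

\begin{prop}\label{prop:main}
Assume {\rm(H1)} and {\rm(H2)}, and fix a sequence of numbers $K'=o(K)$. Far enough along the sequence, the following holds. For every periodic $\psi$ of finite energy with $\|\psi\|_\infty^2\le K'$, whatever its period lattice, there is a measurable map $y\mapsto\vt_y\in\cM$ such that
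\begin{multline*}
\mathcal E(\psi)+\frac\beta2\int f^4\ \ge\ W_*+\frac12\av{W(\Lambda(\vt_y))-W_*}\\
+c\,\Big\langle\iint\Omega(z-y)\,\varpi^2|\psi-v(\vt_y)|^2(t,z)\,dz\,dt\Big\rangle ,
\end{multline*}
where $\Omega(z)=(1+|z|)^{-10}$.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:main}}
All estimates below are uniform in $\psi$ and in its periods.

\subsubsection*{The local fit}
Write $\am\psi(y)=\am(\boldsymbol\psi(y))$; this function lies in $\cF$. Fix $0\le\theta\in C_c^\infty(\R^2)$ with $\theta=1$ on $B(0,2)$. Let $\vt_y$ attain
\[
\delta_y=\min_{\vt\in\cM}\|\theta(\cdot-y)\,\am(\psi-v(\vt))\|_{L^2},
\]
chosen measurably and compatibly with the periods of $\psi$. Put $\Lambda_y=\Lambda(\vt_y)$, $v_y=v(\vt_y)$ and $w^y=\psi-v_y$.

Let $\dd_y$ be the Riemannian distance on $\cM$ for which a tangent vector $X$ has length $|X(\cdot+y)|$, with a fixed Euclidean norm on $\cP_2$. Then $\dd_z\le C(1+|z-y|)^2\dd_y$. By analyticity, restriction to a ball embeds $\cM_0$ in $L^2$. By (H2), the maps $\vt\mapsto\am v(\vt)$ therefore embed $\cM$ with uniform bounds. This has two consequences.

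First, $\dd_y(\vt_y,\vt_z)\le C(\delta_y+\delta_z)$ for $|y-z|\le1$. Chaining along segments gives
\begin{equation}\label{chain}
\av{\dd_{y+a}(\vt_y,\vt_{y+a})^2}\le C(1+|a|)^6\av{\delta^2},
\end{equation}
and the right-hand side is integrable against $\Omega(a)$.

Second, there is a fixed $\delta_*>0$ such that $\vt_y$ is unique and $C^2$ in $y$ on the set $\{\delta_y<\delta_*\}$. Differentiating the orthogonality condition for the minimizer shows that, on this set, $\omega_i=\partial_{y_i}\vt_y$ has $\dd_y$-length at most $C\delta_y$.

\subsubsection*{The energy density}
With $\tilde\theta=\theta/\int\theta$, put
\[
H_y(\psi)=q_+(\boldsymbol\psi(y))+\frac12\int_0^\infty\Big(|\Phi(\psi_0)-m(0)f^2|^2+\tilde\theta*(|\psi|^4-|\psi_0|^4)\Big)(t,y)\,dt .
\]
By \eqref{SOS}, $\av{H_y(\psi)}=\mathcal E(\psi)+\frac\beta2\int f^4$. Define also
\[
\Delta(t,y)=\big(\Phi(\psi_0)-\Phi((v_y)_0)\big)(t,y),\qquad Z_y=\mathcal Z(\boldsymbol w^y(y))+\int|\Delta(t,y)|^2dt ,
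\]
and $Q=\av{Z+\delta^2}$. For a family of functions $F^y(t,z)$ we write
$\Av F=\av{\iint\Omega(z-y)F^y\,dz\,dt}$.

The proposition follows from the next three lemmas.

\begin{lem}\label{lem:rem}
$\Av{\varpi^2|w_0|^2+|w_0|^4}\le CQ$ and $\Av{|w_\perp|^2+|w_\perp|^4}\le o(1)Q$.
\end{lem}

\begin{lem}\label{lem:coer}
$Q\le C\av Z$.
\end{lem}

\begin{lem}\label{lem:null}
$\av{H_y(v_y)+H_y'(v_y)w^y}\ge\av{W(\Lambda_y)}-C\av{|dW(\Lambda_y)|\,\delta_y}-o(1)Q$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Expand the polynomial $H_y$ at $v=v_y$, with $w=w^y$. There are three groups of terms of order at least two.

The first is $q_+(\boldsymbol w^y(y))$. By (H1) it is at least $c\mathcal Z(\boldsymbol w^y(y))-o(1)\delta_y^2$.

The second is the $t$-integral of
\[
\tfrac12|\Delta|^2+\Re\big[\overline{(\Phi(v_0)-m(0)f^2)}\,\Phi(w_0)\big].
\]
On $\cM$ we have $\Phi(v_0)-m(0)f^2=o(1)\varpi^2$. By \eqref{kernel}, the mean of the last term is at most $o(1)\Av{\varpi^2|w_0|^2}$ in modulus.

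The third comes from $|\psi|^4-|\psi_0|^4$. With $\tilde w=|w_0|+|w_\perp|$, its integrand is bounded by
\[
C|v_\perp|(\varpi\tilde w^2+\tilde w^3)+C|w_\perp|(\varpi^2\tilde w+\tilde w^3),
\]
and $|v_\perp|=o(1)\varpi$. Lemma~\ref{lem:rem} and H\"older's inequality now give
\[
\av{H_y(\psi)}\ge\av{H_y(v_y)+H'_y(v_y)w^y}+c\av Z-o(1)Q .
\]
By \eqref{torque}, $C|dW|\delta\le\frac12(W-W_*)+o(1)\delta^2$. Lemmas~\ref{lem:null} and~\ref{lem:coer} then yield
\[
\av{H_y(\psi)}\ge W_*+\tfrac12\av{W(\Lambda_y)-W_*}+cQ,
\]
and we conclude with Lemma~\ref{lem:rem}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rem}]
We have $|v_y-v_z|(t,z)\le C\varpi\min(1,\dd_z(\vt_y,\vt_z))$. For the $\perp$ part, $C$ can be replaced by $o(1)$. By \eqref{chain} it therefore suffices to estimate the diagonal values $w(t,z):=w^z(t,z)$.

The bound on $\varpi^2|w_0|^2$ follows from the definition of $\mathcal Z$ and from $|\am w^z(z)|\le C\delta_z$. Next, $m$ does not vanish on the spectrum of $\kappa$, so there is $\kappa'\in L^1$ with
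\[
|\psi_0|^2\le C\kappa*|\psi_0|^2=C\kappa'*\Phi(\psi_0).
\]
Hence $|w_0|^2\le C|\kappa'|*|\Delta|+C\varpi^2$. This implies $|w_0|^4\le C(|\kappa'|*|\Delta|)^2+C\varpi^2|w_0|^2$, and the first estimate follows.

For the second, write $\psi^\sharp=\psi_\perp-\chi\odot\am\psi$. Let $\Psi$ be the image under $J$ of the field $y\mapsto\boldsymbol v_y^\sharp(y)$. At the point $(t,z)$,
\[
w_\perp=(\psi^\sharp-\Psi)+(\Psi-v_z^\sharp)+\chi\odot\am w^z .
\]
Since $J$ is a contraction, the first term has mean square at most $\av Z/K$. Its squared supremum is at most $C(K'+1)=o(K)$, so the mean of its fourth power is $o(1)Q$. By \eqref{J}, the second term is bounded by
\[
o(1)\varpi\int\Omega(z-y)\min(1,\dd_y(\vt_y,\vt_z))\,dy .
\]
The third is bounded by the same expression plus $o(1)\varpi\int\Omega(z-y)|\am w^y(y)|\,dy$. We conclude by \eqref{chain}, by the inequality $|\am w^y(y)|\le C\int_0^1|w_0(t,y)|\,dt$, and by the first estimate.
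\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coer}]
Put
\[
I_y^2=\int\Omega(z-y)\Big(\int_0^1|w_0^y(t,z)|^2dt+\dd_z(\vt_y,\vt_z)^2\Big)dz .
\]
Then $\av{I^2}\le CQ$. We claim that for each $\eta>0$, far enough along the sequence,
\[
\delta_y^2\le C_\eta(\Omega*Z)(y)+\eta I_y^2 .
\]
Averaging this with a small $\eta$ proves the lemma.

If the claim fails, we translate $y$ to $0$ and obtain a subsequence with $\Omega*Z=o(\delta^2)$ and $I=O(\delta)$, where $\delta>0$. Here and below $\delta$, $I$, $v$ and $w$ are taken at the centre $0$. On $\cM$, the quantities $v_0-f\,\am v$ and $\Phi(v_0)$, evaluated at a point $z$, have Lipschitz constant $o(1)$ for $\dd_z$. So we may replace $v_z$ by $v$ in $Z_z$. In $L^2((0,1)\times\R^2;\Omega\,dz\,dt)$ this gives
\[
w_0=O(\delta),\qquad w_0-f\,\am w=o(\delta),\qquad\Phi(v_0+w_0)-\Phi(v_0)=o(\delta).
\]

For each index choose a depth $t\in(0,1)$ at which the same three estimates hold in $L^2(\Omega\,dz)$. Along a subsequence, $v_0(t)/f(t)\to\vt\in\cM_0$. Moreover $w_0(t)/(\delta f(t))$ and $\am w/\delta$ converge locally uniformly to the same $u\in\cF$, under the uniform bound $C(1+|z|)^5$. In particular $\|\theta u\|_{L^2}=1$. We may assume that $\delta\to\delta_\infty\in[0,\infty]$, and \eqref{kernel} allows us to pass to the limit in $\Phi$.

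If $\delta_\infty=\infty$, then $\Phi(u)=0$. Hence $\kappa*|u|^2=0$, a contradiction.

If $0<\delta_\infty<\infty$, then $\am\psi\to\vt+\delta_\infty u$. This limit lies in $\cM_0$ by Proposition~\ref{prop:L}. Since $\delta$ is a minimal distance, $\delta\to0$, a contradiction.

If $\delta_\infty=0$, then $u$ is tangent to $\cM_0$ by Lemma~\ref{lem:linL}. By minimality it is also orthogonal to the tangent space in $L^2(\theta^2dz)$. So $u=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:null}]
All objects constructed below depend on $(\vt,y)$ covariantly. That is, they are unchanged when $y$ is replaced by $y+a$, and $\vt$ and $w$ by their images under $R_a$ times a phase. We call such an object \emph{small} if at $y=0$ it is $o(1)$ on $\cM$, together with its derivatives along $\cM$ up to a fixed high order.

\smallskip\noindent\emph{Step 1: the differential is a divergence.} For $v=v(\vt)$ we can write
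\[
H'_y(v)w=\Re\iint\big(\overline{\mathsf k_0}\,w_0+\overline{\mathsf k_\perp}\,w_\perp\big)\,dz\,dt,\qquad P\mathsf k_0=\mathsf k_0,\quad P\mathsf k_\perp=0 .
\]
For $\vt\in\cM$, both kernels and their derivatives are $O(\varpi^3(1+|z-y|)^{-N/2})$, and for $\mathsf k_0$ the constant is $o(1)$. We check this for each term of $H_y$.
\begin{itemize}
\item By \eqref{EL}, $q_+\xi_\Lambda=\beta f^2(\xi_\Lambda)_0h_0-N_\Lambda(\xi_\Lambda)$. This is $O(\varpi^3)$, and its $h_0$ component is $o(1)\varpi^3$.
\item The derivative of the second term carries the factor $\Phi(v_0)-m(0)f^2$.
\item In the derivative of the third term, $w_0$ is paired with $|v|^2v-|v_0|^2v_0$.
\end{itemize}

Set
\[
\|w\|_y^2=\iint\Omega(z-y)\,\varpi^2\big(|w_0|^2+\mu^2|w_\perp|^2\big)\,dz\,dt .
\]
We let $\mu\to\infty$ so slowly that $\mu(\xi_\Lambda)_\perp\to0$ in the finitely many norms used, and that Lemma~\ref{lem:rem} gives $\av{\|w^y\|_y^2}\le CQ$. Then $H'_y(v)$ is a small functional for this norm.

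Since $v$ is a critical point of $\av{H_y}$, each of the two kernels $\mathsf k$ satisfies $\int\mathsf k\,dy=0$ at fixed $(t,z)$. Fix $\varrho\in C_c^\infty(\R)$ with integral $1$, put $\tilde{\mathsf k}(y_2)=\int\mathsf k\,dy_1$, and form the vector field
\[
\Big(\int_{-\infty}^{y_1}\big[\mathsf k(\tau,y_2)-\varrho(\tau-z_1)\tilde{\mathsf k}(y_2)\big]d\tau,\ \ \varrho(y_1-z_1)\int_{-\infty}^{y_2}\tilde{\mathsf k}(\tau)\,d\tau\Big).
\]
Its $y$-divergence is $\mathsf k$, and it has the decay of $\mathsf k$ up to two powers. We obtain small functionals $\Xi=(\Xi_1,\Xi_2)$ with $H'_y(v)=\Div_y\Xi$.

\smallskip\noindent\emph{Step 2: the stress.} The function $G(\vt,y)=H_y(v(\vt))$ is defined for all $\vt\in\mathcal T$ near $\cM$. It is periodic in $y$, with mean $W$. Writing $d$ for the differential on $\mathcal T$, we have $dG=H'_y(v)\,dv$. For the term $q_+$ this follows from the identity $q_+(\tilde\xi)-q_+(\xi)=\Re(q_+\tilde\xi+q_+\xi,\tilde\xi-\xi)$ and from \eqref{EL}.

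Both $G$ and $dG$ are small. Hence so are the periodic field $Y=\nabla_y\Delta_y^{-1}(G-W)$ and its differential $dY$. Define the small object
\[
T_i=\Xi_i\circ dv-dY_i\in\cP_2^*.
\]
It satisfies
\begin{equation}\label{stress}
\Div_yT=dG-d(G-W)=dW .
\end{equation}
We claim that there is a small $1$-form $\Upsilon(\vt,y)$ on $\cM$ such that, for vectors $X_1,X_2$ tangent to $\cM$,
\begin{equation}\label{curl}
T_1[X_1]+T_2[X_2]=\partial_{y_2}\Upsilon[X_1]-\partial_{y_1}\Upsilon[X_2]+O\big(|dW|(|X_1|+|X_2|)\big),
\end{equation}
where lengths are measured by $\dd_y$.

To see this, centre the polynomials at $y$. By covariance, $T_i$ then becomes a $\Lambda$-periodic function of $y$ with values in $\cP_2^*$. The derivative $\partial_{y_i}$ becomes
\[
(\nabla_iF)[X]=\partial_{y_i}F[X]+F[\partial_iX].
\]
The operators $\nabla_1,\nabla_2$ commute. On each non-zero Fourier mode, $\nabla_1^2+\nabla_2^2$ is a non-zero scalar plus a nilpotent map, so it is invertible. By \eqref{stress}, the oscillating part of $T$ is divergence free. It therefore equals $(\nabla_2\Upsilon,-\nabla_1\Upsilon)$, with $\Upsilon=(\nabla_1^2+\nabla_2^2)^{-1}(\nabla_2T_1-\nabla_1T_2)$ on these modes.

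For the mean $\bar T$, equation \eqref{stress} reads
\begin{equation}\label{mean}
\bar T_1[\partial_1X]+\bar T_2[\partial_2X]=dW[X]\qquad(X\in\cP_2).
\end{equation}
Consider the map
\[
\mathrm{rot}:(\cP_1\oplus\R X_\Lambda)^2\to\cP_1,\qquad(X_1,X_2)\mapsto\partial_2X_1-\partial_1X_2 .
\]
It is onto, because $X_\Lambda$ is non-degenerate. Its kernel thus has dimension $8-3=5$, so it consists exactly of the gradients of elements of $\cP_2$. Let $\mathcal I$ be a right inverse that depends smoothly on $\Lambda$. Define the mean of $\Upsilon$ to be $\bar T\circ\mathcal I$ on $\cP_1$ and zero on quadratic forms. Any pair $\mathbf X$ differs from $\mathcal I\,\mathrm{rot}\,\mathbf X$ by a gradient, on which \eqref{mean} applies. This proves \eqref{curl}.

\smallskip\noindent\emph{Step 3: conclusion.} On $\{\delta_y<\delta_*\}$ define the periodic vector field
\[
\mathbf j(y)=Y+\Xi[w^y]+\big(-\Upsilon[\omega_2],\Upsilon[\omega_1]\big),
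\]
with all objects evaluated at $(\vt_y,y)$. By the chain rule,
\begin{align*}
\Div\mathbf j={}&G-W+H'_y(v_y)w^y-T_1[\omega_1]-T_2[\omega_2]+\partial_{y_2}\Upsilon[\omega_1]-\partial_{y_1}\Upsilon[\omega_2]\\
&+\sum_i(d\Xi_i[\omega_i])[w^y]-d\Upsilon(\omega_1,\omega_2).
\end{align*}
By \eqref{curl} and $|\omega_i|\le C\delta_y$, this gives
\begin{equation}\label{divj}
G-W+H'_y(v_y)w^y=\Div\mathbf j+O(|dW|\delta_y)+o(1)(\delta_y^2+\|w^y\|_y^2).
\end{equation}

Multiply $\mathbf j$ by a smooth function of $\delta_y^2$ that equals $1$ for $\delta_y\le\delta_*/3$ and $0$ for $\delta_y\ge\delta_*/2$. The gradient of this cutoff is $O(\|w^y\|_y)$. Both $\mathbf j$ and the left-hand side of \eqref{divj} are $o(1)(1+\|w^y\|_y)$. On $\{\delta_y\ge\delta_*/3\}$, all the new terms are therefore $o(1)(\delta_y^2+\|w^y\|_y^2)$. So \eqref{divj} holds in the whole plane for the truncated field. Its divergence has mean zero, and the lemma follows.
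\end{proof}

\section{Abrikosov structure on the surface}\label{sec:surf}

Take a sequence $(b,\nu)$ with $\nu\to\frac\pi2$ in regime (I), or with $\nu\to0$ in regime (II). In regime (I) put $\lambda=(1-b)/\gamma^2$, so that $0\le\lambda\le1+o(1)$ by Proposition~\ref{prop:perp}. After passing to a subsequence we are in one of two cases.
\begin{itemize}
\item \emph{Near the threshold:} regime (II), or regime (I) with $\lambda\to1$. We set $\sigma=(b-\zeta)^{1/2}$.
\item \emph{Away from the threshold:} regime (I) with $\lambda\le1-c$. We set $\sigma=\gamma$.
\end{itemize}
In the coordinates of Section~\ref{sec:lin} write $\varphi=\sigma b^{-1/2}\psi$, and let $q$ be the form of $\sigma^{-2}(L-b)$. The energy per unit area of $\varphi$ is
\begin{equation}\label{scale}
\frac{\sigma^4\sin\nu}{b\gamma}\,\mathcal E(\psi)\quad\text{in regime (I)},\qquad\frac{\sigma^4}{b}\,\mathcal E(\psi)\quad\text{in regime (II)}.
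\end{equation}
In both cases we shall verify (H1), (H2) and
\begin{equation}\label{K}
\sigma^{-2}(b-\zeta)^{1/4}=o(K).
\end{equation}

\subsection{Lattice solutions near the threshold}
\begin{lem}\label{lem:near}
Let $\phi^0=\sqrt2e^{-t}$ in regime {\rm(I)} and $\phi^0=u_0$ in regime {\rm(II)}. Near the threshold, {\rm(H1)}, {\rm(H2)} and \eqref{K} hold with $f=(\beta\int(\phi^0)^4)^{-1/2}\phi^0$.
\end{lem}

\begin{proof}
By Propositions~\ref{prop:perp} and~\ref{prop:par}, we have $\sigma^2=o(\Gamma)$. Moreover $\phi\to\phi^0h_0$ in every $\cB_M$, and $\sigma^2\mathcal R\to0$ in norm on these spaces. Write $\xi=a\phi+\tilde\xi$ with $\tilde\xi\perp\phi$, and put $D=(\xi,(L-\zeta)\xi)\ge\Gamma\|\tilde\xi\|^2$. Then
\[
q(\xi)=\sigma^{-2}D-|a|^2-\|\tilde\xi\|^2,\qquad\beta\int f^2|\xi_0|^2\ge(1-o(1))|a|^2-C|a|\|\tilde\xi\| .
\]
Since $|a|\le C|\am(\xi)|+C\|\tilde\xi\|$, it follows that $q_+(\xi)\ge\frac12\sigma^{-2}D-o(1)|\am(\xi)|^2$.

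Take $\chi=\phi_\perp/\am(\phi)$. Then
\[
\|\xi_0-\am(\xi)f\|\le C\|\tilde\xi\|+o(1)|a|,\qquad\xi_\perp-\am(\xi)\chi=\tilde\xi_\perp-\am(\tilde\xi)\chi .
\]
In regime (II) this gives (H1) with $K=\nu\sigma^{-2}$. In regime (I), \eqref{high} gives $\|\tilde\xi_\perp\|^2\le CD$ and $\|\chi\|^2\le C\gamma^2\le C\Gamma$, so (H1) holds with $K=\sigma^{-2}$. In both regimes \eqref{K} follows.

Equation \eqref{EL} is equivalent to the system
\[
\tilde\xi=\sigma^2\mathcal R\big(\tilde\xi-N_\Lambda(\xi)\big),\qquad a=(\phi,N_\Lambda(\xi)).
\]
For real $a$ in a bounded interval, contraction solves the first equation with $\tilde\xi=o(1)$ in every $\cB_M$. Differentiating it, and raising $M$ to pay for the derivatives of $N_\Lambda$, gives the same bound for all derivatives in $(a,\Lambda)$. For $a>0$ the second equation is then real, because $q(\xi)+(\xi,N_\Lambda(\xi))$ is real. It converges, with all derivatives, to $a=\beta_\Lambda a^3\int(\phi^0)^4$. The positive root of this equation is simple, which proves (H2).
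\end{proof}

\subsection{Lattice solutions away from the threshold}
Let
\[
f(t)=\frac{\sqrt{2\lambda/\beta}}{\sinh(\sqrt\lambda(t+t_0))},\qquad\sqrt\lambda\coth(\sqrt\lambda\,t_0)=1 .
\]
For $\lambda=0$ this means $f=\sqrt{2/\beta}\,\varpi$. We have $1\le t_0\le C$ and
\[
-f''+\lambda f+\beta f^3=0,\qquad f'(0)=-f(0),\qquad|f^{(j)}|\le C\varpi^{j+1}.
\]
At $b=1$ the decay is only algebraic. This is the reason for the weighted norms in the next proof.

\begin{lem}\label{lem:away}
Away from the threshold, {\rm(H1)}, {\rm(H2)} and \eqref{K} hold with this $f$, with $\chi=0$, and with $K=\eps^{1/2}\gamma^{-2}$.
\end{lem}

\begin{proof}
We use the notation of the proof of Proposition~\ref{prop:perp}, so that $q=\fq+\lambda$. Since $(b-\zeta)^{1/4}\le C\eps$, \eqref{K} holds.

\smallskip\noindent\emph{Step 1: proof of {\rm(H1)}.} The form $\|\alpha'\|^2-|\alpha(0)|^2+\int(\lambda+\beta f^2)|\alpha|^2$ has $f$ in its kernel. So it is unchanged when $\alpha$ is replaced by $\tilde\alpha=\alpha-\alpha(0)f/f(0)$. By \eqref{split},
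\[
q_+(\xi)\ge\tfrac12\|\tilde\alpha'\|^2+\tfrac12\fn(\xi-\iota\alpha)-C\eps|\alpha(0)|^2 .
\]
Now $\alpha-\am(\xi)f=\tilde\alpha-\am(\tilde\alpha h_0)f$, and Hardy's inequality gives $\|\varpi\tilde\alpha\|\le2\|\tilde\alpha'\|$. Also
\[
|\alpha(0)|\le C|\am(\xi)|+C\|\tilde\alpha'\|,\qquad\gamma^{-2}\|\xi_\perp\|^2\le C\fn(\xi-\iota\alpha)+C|\alpha(0)|^2 .
\]
Together these give (H1).

\smallskip\noindent\emph{Step 2: the model operators.} Let $\mathcal L_\pm=-\partial_t^2+\lambda+(2\pm1)\beta f^2$ on real functions, with the Robin condition. Consider data $\tilde\alpha\mapsto\int F_0\tilde\alpha+F_1\tilde\alpha'$ with $[F_0]_{7/2}+[F_1]_{5/2}\le1$. For $\mathcal L_-$, assume that the data annihilate $f$. We claim that there is a solution $\alpha$, depending linearly on the data, with
\[
[\alpha]_{3/2}+[\alpha']_{5/2}\le C\qquad\text{uniformly in }\lambda.
\]

The functions $f_-=f$ and $f_+=-f'$ are positive decreasing solutions of the two differential equations. With $p_\pm=-f_\pm'/f_\pm$, the form of $\mathcal L_\pm$ is
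\[
\|\alpha'+p_\pm\alpha\|^2+(p_\pm(0)-1)\alpha(0)^2 .
\]
Here $p_-=\sqrt\lambda\coth(\sqrt\lambda(t+t_0))$ and $p_+=2p_--\lambda/p_-$. Both are comparable to $\sqrt\lambda+\varpi$, and $p_-(0)=1$, $p_+(0)=2-\lambda$. For $x=\sqrt\lambda(t+t_0)$ and $\tilde p=x\coth x$ we have $\tilde p^2\ge1+\frac23x^2$. Hence
\begin{equation}\label{sqrt3}
(t+t_0)p_+=2\tilde p-\frac{x^2}{\tilde p}\ge\frac{\tilde p}2+\frac3{2\tilde p}\ge\sqrt3>\frac32 .
\end{equation}

Put $F(t)=f_\pm(t)^{-1}\int_t^\infty f_\pm(F_0-p_\pm F_1)$. Since $\int_t^\infty p_\pm f_\pm=f_\pm(t)$, we have $|F|\le C\varpi^{5/2}$. After an integration by parts, the equation becomes
\[
\alpha'+p_\pm\alpha=F+F_1,\qquad(p_\pm(0)-1)\alpha(0)=F(0).
\]
Let $t_\lambda=\lambda^{-1/2}\in(1,\infty]$. For $\mathcal L_+$ the second condition fixes a bounded $\alpha(0)$, and \eqref{sqrt3} gives $|\alpha|\le C\varpi^{3/2}$. For $\mathcal L_-$ the second condition is our assumption on the data, and we choose $\alpha/f$ to vanish at $t_\lambda$. As $f$ is comparable to $\varpi$ on $(0,t_\lambda)$, we again get $|\alpha|\le C\varpi^{3/2}$ there. For $t\ge t_\lambda$, the bound $p_\pm\ge\sqrt\lambda$ gives $|\alpha|\le Ct_\lambda\varpi^{5/2}$ in both cases. Thus $p_\pm|\alpha|\le C\varpi^{5/2}$ everywhere, and the claim follows.

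\smallskip\noindent\emph{Step 3: proof of {\rm(H2)}.} Let $\cX=\cX_{3/2,5/2}$ and $\cY=\cY_{7/2,5/2}$, and put
\[
\xi^{\rm app}=\iota f_\Lambda+\frac{\eps\gamma}{\sqrt2}f_\Lambda'h_1 .
\]
Its residual in \eqref{EL} is $O(\eps)$ in $\cY$. To check this, test with $\alpha h_0+\eta$ and use \eqref{split}. The leading terms cancel by the equation for $f_\Lambda$. Three terms decay too slowly to be estimated directly. The terms $\eps^2(\alpha',f_\Lambda')$ and $\sqrt2\eps\gamma^{-1}(\eta_1,f_\Lambda')$ each occur twice, with opposite signs. The third is a multiple of $\eps^2(\eta_2',f_\Lambda')$, which we integrate by parts. All other terms are $O(\eps)$, by facts (a) and (b) in the proof of Proposition~\ref{prop:perp} and by $|f''|+\lambda|f'|\le C\varpi^3$.

Write $\xi=\xi^{\rm app}+\tilde\xi$, and let $\alpha=\tilde\xi_0$. We have $\|\tilde\xi(t)\|_M\le C\varpi^{3/2}\|\tilde\xi\|_\cX$ and $[\tilde\xi_\perp]_{5/2}\le C\gamma\|\tilde\xi\|_\cX$. By (a) and (b) again, for $\|\tilde\xi\|_\cX\le1$ equation \eqref{EL} takes the form
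\[
\mathcal A\tilde\xi=O(\eps)+O(\eps\|\tilde\xi\|_\cX)+O(\|\tilde\xi\|_\cX^2)\qquad\text{in }\cY,
\]
with a polynomial right-hand side. Here $\mathcal A=\mathcal L_+\oplus\mathcal L_-\oplus\fn$ acts on $(\Re\alpha,\Im\alpha,\tilde\xi-\iota\alpha)$. It does not depend on $\Lambda$, because $\beta_\Lambda f_\Lambda^2=\beta f^2$.

By Step 2 and fact (c), $\mathcal A$ has a uniformly bounded right inverse $\cY\to\cX$ modulo real multiples of $i1_{(0,1)}h_0$. Contraction gives $\tilde\xi=O(\eps)$ in $\cX\subset\cB_M$, solving \eqref{EL} up to such a multiple. Pairing the equation with $\xi$ and taking imaginary parts shows that the multiple is zero. The derivatives in $\Lambda$ are estimated as in Lemma~\ref{lem:near}.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:asy}}
It remains to check the bound on $\|\psi\|_\infty$ required by Proposition~\ref{prop:main}. A standard localization is enough.

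\begin{lem}\label{lem:sup}
Let $\zeta<b\le1$. Let $\varphi$ minimize \eqref{GL} in a box, or in a periodicity class, possibly under the constraint $\varphi=0$ for $x_1\ge T$. Then $\|\varphi\|_\infty^2\le C(b-\zeta)^{1/4}$, with an absolute constant $C$.
\end{lem}

\begin{proof}
By truncation, $|\varphi|\le1$. Let $R=(b-\zeta)^{-1/2}\ge1$. Take a cutoff $0\le\theta\le1$ which equals $1$ on a ball of radius $R$, is supported in the doubled ball, and has $|\nabla\theta|\le C/R$. Test the Euler--Lagrange equation with $\theta^4\varphi$ and use the definition of $\zeta$. This gives
\[
b\int\theta^4|\varphi|^4\le CR^{-2}\int\theta^2|\varphi|^2\le CR^{-1/2}\Big(\int\theta^4|\varphi|^4\Big)^{1/2}.
\]
Since $b\ge\Theta_0$, the integral of $|\varphi|^4$ over any unit ball is at most $C/R$. By Kato's inequality, $-\Delta|\varphi|\le|\varphi|$ after extension by zero and even reflection. The mean value inequality finishes the proof.
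\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to show that every sequence as above has a subsequence along which the conclusions hold. By Lemmas~\ref{lem:near} and~\ref{lem:away}, we may apply Proposition~\ref{prop:main} to all periodic states that satisfy the bound of Lemma~\ref{lem:sup}.

Let $\mathcal G$ consist of the states $v(\vt)$ with $\vt\in\cM$ and $W(\Lambda(\vt))=W_*$, written in the original variables. Let $e_*$ be their common energy per unit area. By (H2), the boundary value of $v(\vt)$ is $C^1$-close on a cell to $f(0)\vt$. It therefore has exactly one zero per cell, and this zero is non-degenerate.

Fix any periodicity class. A minimizer subject to $\varphi=0$ for $x_1\ge T$ exists, and by Proposition~\ref{prop:main} its energy per unit area is at least $e_*$. Letting $T\to\infty$ extends this bound to all periodic states. A state attaining $e_*$ is a minimizer in its class, so the proposition applies to it. Both remainder terms then vanish, and the state belongs to $\mathcal G$.

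Cutting off an element of $\mathcal G$ near the lateral faces gives $E(b,\nu,\ell)\le4\ell^2e_*+C\ell$; from here on constants may depend on $(b,\nu)$. Conversely, choose $\ell'\in[\ell,\ell+C]$ with $4\ell'^2\sin\nu\in2\pi\Z$. Extend $\varphi_\ell$ by zero to the box of half-side $\ell'$, and then periodically. Proposition~\ref{prop:main} gives $E(b,\nu,\ell)\ge4\ell^2e_*-C\ell$. Hence $e_*=e(b,\nu)$, which proves (i), (ii) and the first part of (iii).

The same comparison shows that both remainder terms of the proposition have integral $O(\ell)$ over the box. By compactness of $\cM$, at a point $y$ where both integrands are small enough, $\varphi_\ell$ is within $\eta$ of $\mathcal G$ on the corresponding cylinder. Chebyshev's inequality completes the proof of (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asy}]
By Proposition~\ref{prop:perp}, $1-\zeta\sim\gamma^2\sim\frac18\cos^4\nu$. The statements about the lattices follow from $\cM\to\cM_0$ and the changes of variables in Section~\ref{sec:lin}. By \eqref{W} we have $W_*=o(1)$, so the minimum of $\mathcal E$ is $-\frac\beta2\int f^4+o(1)$.

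Away from the threshold, $p=-f'/f$ satisfies $p^2=\lambda+\beta f^2/2$. Taking $p$ as the variable of integration,
\[
\frac\beta2\int_0^\infty f^4\,dt=\frac2\beta\int_{\sqrt\lambda}^1(p^2-\lambda)\,dp=\frac2{3\beta}(1-\sqrt\lambda)^2(1+2\sqrt\lambda).
\]
With \eqref{scale} this gives the first formula.

Near the threshold, $\frac\beta2\int f^4=(2\beta\int(\phi^0)^4)^{-1}$. In regime (II) this gives the second formula. In regime (I) it gives $e(b,\nu)\sim-(b-\zeta)^2/(2\beta\gamma)$, which agrees with the first formula when $\lambda\to1$. Since the sequence was arbitrary, the asymptotics are uniform in $b$.
\end{proof}

\end{document}
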